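\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheoremstyle{st}{4pt}{4pt}{\itshape}{}{\bfseries}{}{0.5em}{#2 -- #1.}
\theoremstyle{st}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sB}{\mathsf B}
\newcommand{\bU}{\mathbf U}
\newcommand{\bS}{\mathbf S}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbf P}
\newcommand{\ov}{\overline}
\newcommand{\cov}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
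\DeclareMathOperator{\Loc}{Loc}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\LARGE\bf A non-Gaussian continuum limit\\[3pt] for the focusing $\Phi^4_4$ equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{0.82\textwidth}
\begin{center}\textbf{Abstract}\end{center}
\footnotesize
We renormalise a scaling critical singular stochastic PDE: the heat equation on the four dimensional torus with spacetime white noise and focusing nonlinearity $\lambda|u|^2u$, where $u$ has a large but fixed number of components. For suitable choices of the coupling and mass constants, the solutions of the regularised equations started from zero have lifetimes bounded below in probability and form a tight family. None of their limit points is Gaussian. The running coupling constant can be read off a single sample, and it decays like the inverse logarithm of the scale. The proof replaces the finite family of trees of the subcritical theory by finitely many Taylor coefficients of an analytic effective force.
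\end{minipage}
\end{center}

\bigskip

\section{Introduction}

\noindent{\it \S1 The subcritical barrier.} The theory of regularity structures \cite{Hai14,BHZ,BCCH,CH} writes the solution of a renormalised stochastic PDE as a continuous function of a model, a finite family of polynomials of the noise indexed by trees. Inductive proofs of the convergence of models were found by Linares, Otto, Tempelmayr \& Tsatsoulis \cite{LOTT}, Hairer \& Steele \cite{HS} and Bailleul \& Hoshino \cite{BH}. The last work is our starting point. Its main theorem needs the family of trees to be finite, and every tree other than the noise to have degree larger than $-|\mathfrak s|/2$, where $|\mathfrak s|$ is the parabolic dimension.

Both conditions fail in the dimension of interest for quantum field theory. Consider the equation
\begin{equation}\label{Eq}
(\partial_t-\Delta)u_\eps=\lambda_\eps|u_\eps|^2u_\eps+m_\eps u_\eps+\xi_\eps,\qquad u_\eps(0,\cdot)=0,
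\end{equation}
for an $\R^N$-valued function on $\R_+\times\T^4$. Here $\xi$ is an $\R^N$-valued spacetime white noise and $\xi_\eps=\varrho_\eps*\xi$, with $\varrho_\eps(t,x)=\eps^{-6}\varrho(\eps^{-2}t,\eps^{-1}x)$. The mollifier $\varrho$ is smooth, even in $x$, supported in the unit parabolic ball and has integral $1$. For this equation $|\mathfrak s|=6$, and the infinitely many trees obtained by iterating the cubic term all have degree $-3$. We ask whether \eqref{Eq} can have a limit that is not Gaussian.

\medskip

\noindent{\it \S2 Critical equations and asymptotic freedom.} Most results on critical equations give Gaussian limits in a weak coupling regime; see \cite{CET,CGT,GR} for instance. Non-Gaussian limits are known for the critical stochastic heat flow of Caravenna, Sun \& Zygouras \cite{CSZ} and the critical KPZ process \cite{KPZ2}, which come from a linear equation and its logarithm. For the defocusing sign, Aizenman \& Duminil-Copin \cite{ADC} proved that the scaling limits of the scalar lattice $\Phi^4_4$ measure are Gaussian.

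Symanzik \cite{Sym} observed that the opposite sign is asymptotically free: formally, the effective coupling goes to $0$ at small scales. There is no Gibbs measure for this sign. The constructions of Rivasseau \cite{Riv} and Gaw\k{e}dzki \& Kupiainen \cite{GK} concern the planar theory and an analytic continuation, and do not provide probability measures. The parabolic equation, on the other hand, makes sense for either sign until it blows up. The danger is that it blows up at once, since the noise may nucleate a singularity at any small scale.

\medskip

\noindent{\it \S3 Our main results.} We show that this does not happen when $N$ is large. The integer $N$ is fixed as $\eps$ goes to $0$.

\begin{thm}\label{ThmA}
There is an $N_0=N_0(\varrho)$ with the following property. For $N\ge N_0$ and all small $\eps$ there are constants $\lambda_\eps>0$ and $m_\eps$, with
\[
\lim_{\eps\to0}\lambda_\eps|\log\eps|=\frac{16\pi^2}{N+8},
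\]
random times $\tau_\eps\in[0,1]$ and random distributions $\hat u_\eps$ on $\R\times\T^4$ such that
\begin{itemize}
\item[--] the solution $u_\eps$ of \eqref{Eq} exists on $[0,\tau_\eps]$ and is equal to $\hat u_\eps$ there,
\item[--] one has $\Pb(\tau_\eps\le t)\le C(\sqrt t+\eps)$ for all $t>0$, with $C$ independent of $t$ and $\eps$,
\item[--] the family $(\hat u_\eps)$ is tight in the parabolic H\"older space $C^{-1-\kappa}_{\rm loc}$, for any $\kappa>0$.
\end{itemize}
\end{thm}

The nonlinearity survives although $\lambda_\eps$ goes to $0$. Write $\cL=\partial_t-\Delta$. For a test function $\psi$, a scale $\mu$ and a point $z=(t,x)$ set
\[
\psi^\mu_z(t',x')=\mu^{-1}\psi\Big(\frac{t'-t}{\mu^2},\frac{x'-x}\mu\Big),\qquad Z_\mu(z)=\big\langle\cL u^1,\cL\psi^\mu_z\big\rangle,
\]
where $u^1$ is the first component of $u$.

\begin{thm}\label{ThmB}
There are $L>1$ and a non-zero $\psi\in C_c^\infty(\R^5)$ such that every limit point in law $(u,\tau)$ of $(\hat u_\eps,\tau_\eps)$, as $\eps\to0$, has the following properties.
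\begin{itemize}
\item[(a)] No Gaussian random distribution coincides with $u$ on $(0,\tau)\times\T^4$.
\item[(b)] Let $\chi\in C_c^\infty\big((0,\infty)\times\T^4\big)$ have integral $1$. Almost surely on the event where the support of $\chi$ lies in $\{t<\tau\}$, one has, as $\mu\to0$ along the powers of $L$,
\[
|\log\mu|\bigg\{\int\chi Z_\mu^4-3\Big(\int\chi Z_\mu^2\Big)^2\bigg\}\longrightarrow\frac{1152\,\pi^2}{N+8}\int\psi^2|\nabla_x\psi|^2>0.
\]
\end{itemize}
\end{thm}

We do not prove that the limit point is unique, and we make no attempt at optimising $N_0$.

\medskip

\noindent{\it \S4 What is new, and what is borrowed.} As far as we know, this is the first construction of a non-Gaussian continuum limit for a $\Phi^4_4$ equation. From \cite{LOTT,HS,BH} we keep the plan of an induction that controls fluctuations by a gain of $|\mathfrak s|/2$ in regularity and treats expectations separately. Our induction runs over scales rather than trees, and the gain comes from resampling the noise rather than from a spectral gap inequality. Effective forces were introduced for subcritical equations by Kupiainen \cite{Kup} and Duch \cite{Duch}. The use of independence to contract directions that expand deterministically goes back at least to Bricmont \& Kupiainen \cite{BK}. Our localisation operator is a continuum version of that of Brydges \& Slade \cite{BS}. The value of the one-loop coefficient is classical.

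Three points are specific to the present problem. Infinitely many trees have to be summed. The noise is itself marginal, as every scale creates new white noise. Above all, large fields cannot be controlled by any a priori bound, so they must be excluded at all small scales simultaneously. This requires a tail estimate whose rate does not depend on $N$.

\medskip

\noindent{\it \S5 The picture.} At scale $L^{-k}$ the effective coupling is close to $1/(bk)$, with $b$ proportional to $N+8$. The largest value of the normalised noise over the $L^{6k}$ boxes of that scale is of order $\sqrt k$, uniformly in $N$ once $k$ is large. In the worst box the nonlinearity thus has relative strength of order $1/N$. So for large $N$ all boxes of all small scales are perturbative. A heuristic computation with instantons suggests that the true threshold is $N>10$.

\medskip

\noindent\textbf{Organisation of the work.} Section \ref{SecSetting} contains two deterministic lemmas. Section \ref{SecFlow} defines the effective forces, states the main estimate and derives Theorem \ref{ThmA} from it. Section \ref{SecMech} describes the induction that gives this estimate; its lemmas are proved in Section \ref{SecProofs}. Theorem \ref{ThmB} is proved in Section \ref{SecB}. Appendix \ref{App} deals with sums of weakly dependent fields.

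\section{Kernels, forces and notations}\label{SecSetting}

For $z=(t,x)\in\R^5$ we set $|z|=|t|^{1/2}+|x|$, and $B(z,R)$ is the corresponding ball. The length $|a|$ of a multi-index counts the time index twice. Functions on $\R\times\T^4$ are seen as periodic functions on $\R^5$. We identify a kernel with its convolution operator and set
\[
\mu_k=L^{-k},\qquad\rho_k=M\sqrt k,\qquad J=J_k=\lceil\log^2k\rceil,\qquad b=\frac{(N+8)\log L}{16\pi^2},\qquad\sC[\varphi]=|\varphi|^2\varphi.
\]
Our constants are chosen in the order
\[
L\ \text{large},\quad C_\star\ \text{large},\quad\delta\ \text{small},\quad M\ \text{large},\quad N\ \text{large},\quad k_0\ \text{large},
\]
and all scale indices are at least $k_0$. The letters $C,c$ denote constants that depend only on $L$ and $\varrho$, while $C_0$ is absolute. A constant $C_N$ may depend on $L,C_\star,\delta,M,N$, and on $p$ when a fixed moment $\|\cdot\|_p=\|\cdot\|_{L^p(\Pb)}$ is considered. The symbol $o(1)$ refers to $k\to\infty$, uniformly in $\eps$. A bar denotes an expectation.

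\medskip

\noindent{\it \S1 Kernels.} Let $G$ be the heat kernel. Fix a kernel $K$ that is equal to $G$ near $0$, smooth elsewhere, even in $x$, supported in $B(0,1)\cap\{t\ge0\}$, and annihilates the polynomials of degree at most $3$. (Cut off $G$ and subtract a smooth function with the same moments.) Then $\theta=\delta_0-\cL K$ is smooth and preserves the polynomials of degree at most $5$. Let $K_k$ and $\theta_k$ be the rescalings at scale $\mu_k$ for which $G\theta_k=G-K_k$, and set
\begin{equation}\label{Gamma}
\Gamma_k=K_{k-1}+\theta_{k-1}K_{k-1}-K_k=G(\theta_k-\theta_{k-1}^2),\qquad S_{k,j}=\theta_k\theta_{k+1}\cdots\theta_{j-1}.
\end{equation}
The kernel $\Gamma_k$ is smooth, supported in $B(0,2L\mu_k)\cap\{t\ge0\}$, and annihilates the polynomials of degree at most $3$. For $j>k$ the kernel $S_{k,j}$ is supported in $B(0,2\mu_k)$ and
\begin{equation}\label{Sbound}
|\partial^aS_{k,j}|\le C_a\mu_k^{-6-|a|},\qquad|\partial^a(S_{k,j+1}-S_{k,j})|\le C_aL^{-4(j-k)}\mu_k^{-6-|a|}.
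\end{equation}
Indeed the derivatives of $S_{k,j}$ grow at most like $\|\theta\|_{L^1}^{j-k}$, while $\theta_j-\delta_0$ gains a factor $L^{-6(j-k)}$. So $S_{k,\infty}\in C_c^\infty$ exists.

\medskip

\noindent{\it \S2 Forces.} A \emph{field} is a map $\varphi:\R^5\to\R^N$ whose derivatives of order $|a|\le4$ are continuous and grow at most polynomially. Set
\[
\|\varphi\|_{k,z,R}=\max_{|a|\le4}\ \sup_{B(z,R\mu_k)}\mu_k^{1+|a|}|\partial^a\varphi|,\qquad\|\varphi\|_k=\sup_{z}\|\varphi\|_{k,z,0}.
\]
A \emph{force} is a series $F=\sum_{m\ge0}F^{(m)}$, where $F^{(m)}(z)$ is a symmetric $m$-linear map from fields to $\R^N$, measurable in $z$. We write $F[\varphi](z)=\sum_mF^{(m)}(z)(\varphi,\dots,\varphi)$. Kernels act on forces through the variable $z$. Denote by $[F^{(m)}]_k(z)$ the best constant in
\[
\mu_k^3\,\big|F^{(m)}(z)(\varphi_1,\dots,\varphi_m)\big|\le[F^{(m)}]_k(z)\ \sup_{R\ge0}\,e^{-R}\prod_i\|\varphi_i\|_{k,z,R},
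\]
and set
\[
|F|_k(z)=\sum_m\rho_k^m[F^{(m)}]_k(z),\qquad\|F\|_k=\sum_m\rho_k^m\sup_z\,[F^{(m)}]_k(z).
\]
The \emph{weak} norms $[\cdot]^w_k$, $|\cdot|^w_k$, $\|\cdot\|^w_k$ are defined with $e^{-R/2}$ and $\rho_k/2$ in place of $e^{-R}$ and $\rho_k$.

The force $\Loc F$ is obtained by replacing each argument of $F(z)$ by its Taylor expansion at $z$, and keeping the tuples of monomials $(\cdot-z)^{a_i}$ with $\sum_i(1+|a_i|)\le3$. It is a combination of
\[
1,\qquad\partial^a\varphi\ \ (|a|\le2),\qquad\varphi\otimes\varphi,\qquad\varphi\otimes\nabla_x\varphi,\qquad\varphi\otimes\varphi\otimes\varphi
\]
with tensor coefficients that depend on $z$. Such forces are called \emph{local}. A force is \emph{irrelevant} if $\Loc F=0$.

\begin{lem}\label{LemScale}
One has $[\Loc F^{(m)}]_k\le C_0[F^{(m)}]_k^w$. Let $j>k$ and let $S$ be supported in $B(0,2\mu_k)$ with $|S|\le\mu_k^{-6}$. With averages taken over $B(z,2\mu_k)$,
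\[
[SF^{(m)}]_k(z)\le C_0L^{(3-m)(j-k)}\fint[F^{(m)}]_j^w.
\]
If $F$ is irrelevant then so is $SF$, and $|SF|_k(z)\le C_0L^{-(j-k)}\fint|F|_j^w$.
\end{lem}

\begin{proof}
The first bound holds as polynomials grow more slowly than the weight. The second follows from $\|\varphi\|_{j,z',R}\le L^{-(j-k)}\|\varphi\|_{k,z,2+R/L}$, for $z'\in B(z,2\mu_k)$. It gives the last bound in degrees $m\ge4$. A force is irrelevant if and only if it vanishes on all tuples of polynomials with $\sum_i(1+\deg p_i)\le3$; this is preserved by $S$. For $m\le3$ split each argument into its Taylor terms at $z'$ of degrees $d=0,1,2$ and a remainder, to which we assign $d=3$. The $\|\cdot\|_{j,z',R}$ norm of each piece is at most $C_0(1+R)^4L^{-(1+d)(j-k)}\|\varphi\|_{k,z,2+R/L}$. Only the tuples with $\sum_i(1+d_i)\ge4$ contribute.
\end{proof}

We take $L\ge256$ so large that $\theta_{k-1}$ contracts irrelevant forces by a factor $1/100$ from scale $k$ to scale $k-1$.

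\medskip

\noindent{\it \S3 Summing the trees of one scale.} The equation
\begin{equation}\label{Fix}
\widetilde F[\varphi]=F\big[\varphi+\Gamma_k\widetilde F[\varphi]\big]
\end{equation}
has the formal solution $\widetilde F=\sum_{v\ge1}\cN_v(F,\dots,F)$. Here $\cN_v(F_1,\dots,F_v)$ is a sum over planar rooted trees with $v$ vertices, listed in depth-first order. The $i$-th vertex has some arity $m_i$ and carries $F_i^{(m_i)}$. Each of its $m_i$ slots receives either $\varphi$, or $\Gamma_k$ applied to a child. Such a tree has degree $1+\sum_i(m_i-1)$. Set $\cQ_k(F)=\widetilde F-F$ and
\[
\cM g(z)=g(z)+\mu_k^{-6}\int e^{-|z-z'|/(32\mu_k)}g(z')\,dz'.
\]

\begin{lem}\label{LemTrees}
We omit the index $k$. For any set $\mathcal I$ of at most $16$ indices,
\begin{equation}\label{Tree}
|\cN_v(F_1,\dots,F_v)|^w\le C^v\rho^{1-v}\prod_{i\in \mathcal I}\cM|F_i|\ \prod_{i\notin \mathcal I}\|F_i\|.
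\end{equation}
If $\|F\|,\|F'\|\le C\delta\rho$ then $\|\cQ(F)\|^w\le C\delta^2\rho$, the identity \eqref{Fix} holds for $\|\varphi\|\le\rho/2$, and
\begin{align}
|\cQ(F)-\cQ(F')|^w&\le C\min\big(\delta,\ \rho^{-1}\cM(|F|+|F'|)\big)\,\cM|F-F'|,\label{Q1}\\
|\cQ(F)^{(0)}-\cQ(F')^{(0)}|^w&\le C\rho^{-1}\cM\big(|F^{(\le2)}|+|F'^{(\le2)}|\big)\,\cM|F-F'|,\label{Q2}\\
|\cQ(F)^{(\le1)}|^w&\le C\rho^{-1}\big(\cM|F^{(\le2)}|\big)^2,\qquad|\cQ(F)^{(3)}|^w\le C\cM|F^{(\le2)}|.\label{Q3}
\end{align}
\end{lem}

\begin{proof}
Use units where $\mu_k=1$, fix a tree and apply the definition of $[\cdot]$ at each vertex. The value of the tree at $z$ is at most
\[
C^v\sup\ \prod_ie^{-R_i}g_i(y_i)\ \prod_l\|\varphi_l\|_{k,z,R},\qquad R=2Lv+\sum_iR_i.
\]
The supremum is over the $R_i\ge0$ and the $y_i\in B(z,R)$. For the root $g_1=[F_1^{(m_1)}](z)$, and otherwise $g_i(y)$ is the integral of $[F_i^{(m_i)}]$ over $B(y,2L)$. For $i\in \mathcal I$ we use $g_i(y_i)\le Ce^{R/32}\cM[F_i^{(m_i)}](z)$, which leaves the weight $e^{-R/2}$. There are at most $\prod_i2^{m_i}$ trees with given arities, and $(\rho/2)^{1+\sum(m_i-1)}\prod_i2^{m_i}=(\rho/2)^{1-v}\prod_i\rho^{m_i}$. This gives \eqref{Tree}, and the same bound for $\|\cN_v\|^w$ when $\mathcal I$ is empty. So the series converges absolutely and solves \eqref{Fix}.

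For the other bounds expand the differences by multilinearity. If $v\ge2$, a tree of degree at most $1$ has two vertices of arity at most $2$, and a tree of degree $3$ has one. Put in $\mathcal I$ the vertices that appear on the right hand sides.
\end{proof}

\section{The effective forces}\label{SecFlow}

\subsection{Definition.} Let $n$ be given by $\mu_{n+1}<\eps\le\mu_n$. Write $\lambda_\eps=\lambda_n$ and $m_\eps=\mu_n^{-2}r_n$. We consider two systems, the \emph{stationary} one and the \emph{half-line} one, with bare forces
\[
\Lambda_n[\varphi]=\xi_\eps+\mu_n^{-2}r_n\varphi+\lambda_n\sC[\varphi],\qquad\Lambda_n^+=\mathbf 1_{t\ge0}\,\Lambda_n.
\]
The exponent $+$ is omitted in statements about both systems. At the last scale we redefine $\Gamma_n=K_{n-1}+\theta_{n-1}K_{n-1}$. This kernel is only integrable, but the bare force reads only the value of its arguments. So Lemma \ref{LemTrees} holds for $k=n$ if $|F|_n(z)$ is replaced by its supremum over $B(z,\mu_n)$. All bounds on bare forces are understood in this way.

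For a local force $\Lambda$ at scale $j$, define $\cT\Lambda$ by retracting radially each $\Lambda^{(m)}(z)$ on the ball $\{|\cdot|_j(z)\le\delta\rho_j\}$. This map is $2$-Lipschitz at each point. Starting from $I_n=0$ define
\begin{equation}\label{Flow}
\begin{aligned}
F_j&=\cT\Lambda_j+I_j,&Q_j&=\cQ_j(F_j)+\sB_j,\\
\Lambda_{j-1}&=\Loc\theta_{j-1}(\Lambda_j+Q_j),\qquad&I_{j-1}&=\theta_{j-1}I_j+(1-\Loc)\theta_{j-1}(\cT\Lambda_j+Q_j).
\end{aligned}
\end{equation}
The local forces $\Lambda_j$ play the role of the model, and the $I_j$ are irrelevant. In the stationary system $\sB_j=0$. In the half-line system
\[
\sB_j[\varphi](t,x)=-c_j\,\mu_j^{-2}\,\mathbf 1_{0\le t\le\mu_j^2}\,\varphi(0,x),\qquad|c_j|\le\delta^2.
\]
This term removes a marginal boundary divergence, and it vanishes on all the fields that enter the solution of \eqref{Eq}. The constant $c_j$ is fixed in \eqref{cj}. Lemmas \ref{LemScale} and \ref{LemTrees} give by induction the deterministic bounds
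\begin{equation}\label{Det}
\|F_j\|_j\le C\delta\rho_j,\qquad\|Q_j\|_j^w\le C\delta^2\rho_j.
\end{equation}
With $T_j=\cT\Lambda_j-\Lambda_j$ one has
\begin{gather}
F_{j-1}=\theta_{j-1}(F_j+Q_j)+T_{j-1}-\Loc\theta_{j-1}T_j,\label{Rec}\\
\Lambda_k=\Loc\Big(S_{k,l}\Lambda_l+\sum_{k<j\le l}S_{k,j}Q_j\Big)\qquad(k<l\le n).\label{Duh}
\end{gather}

Both systems are invariant in law under $O(N)$, space translations and $x\mapsto-x$. So all components of even degree are centred. For the stationary system
\[
\ov{\Lambda_k}[\varphi]=\mu_k^{-2}r_k\,\varphi+\sum_{|a|=2}\nu_{k,a}\,\partial^a\varphi+\lambda_k\,\sC[\varphi],
\]
which defines the running constants. They are continuous functions of $(r_n,\lambda_n)$ by \eqref{Q1}. As $\theta$ preserves the polynomials of low degree,
\begin{equation}\label{MeanRec}
\ov{\Lambda_{k-1}}=\ov{\Lambda_k}+\Loc\ov{Q_k}.
\end{equation}
For centred stationary fields set $\cov fg=\int_{\R\times\T^4}\E[f^1(z)g^1(0)]\,dz$. This is a non-negative bilinear form, and convolving $f$ with a kernel multiplies it by the integral of the kernel. The running strength of the noise is $\sigma_k^2=\cov{\Lambda_k^{(0)}}{\Lambda_k^{(0)}}$. Note that $\nu_n=0$ and $\sigma_n=1$.

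\subsection{The main estimate.}

\begin{thm}\label{ThmMain}
For all small $\eps$ one can choose $(r_n,\lambda_n)$ such that $r_{k_0}=0$, $\lambda_{k_0}=1/(bk_0)$, and for $k_0\le k\le n$
\[
bk\lambda_k=1+o(1),\qquad\Pb\big(T_k^+\ne0\text{ somewhere on }[0,1]\times\T^4\big)\le CL^{-k}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The behaviour of $\lambda_\eps$ is the case $k=n$. Let $\mathsf k$ be the smallest $k\in[k_0,n-1]$ such that $T_j^+=0$ on $\{t\le1\}$ for all $j\ge k$, and set $\tau_\eps=\mu_{\mathsf k}^2$. If there is no such $k$ set $\mathsf k=\infty$, $\tau_\eps=0$ and $\hat u_\eps=0$. Since $\Pb(\mathsf k>k)\le C\mu_k$ for $k_0\le k<n$, we have the bound on $\tau_\eps$.

Take $k=\mathsf k$. The smooth kernel $G\theta_k$ maps a function bounded by $\mu_k^{-3}$ and supported in $\{0\le t\le\mu_k^2\}$ to a field with $\|\cdot\|_k\le C$. By \eqref{Det} the equation
\[
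\varphi_k=G\theta_k\big(\mathbf 1_{0\le t\le\mu_k^2}\,F_k^+[\varphi_k]\big)
\]
is a contraction on the periodic fields with $\|\varphi_k\|_k\le\rho_k/2$. Set $f_k=F_k^+[\varphi_k]$ and, for $k<j\le n$,
\begin{equation}\label{Up}
f_j=\widetilde{F_j^+}[\varphi_{j-1}],\qquad\varphi_j=\varphi_{j-1}+\Gamma_jf_j,\qquad\text{so that}\quad f_j=F_j^+[\varphi_j].
\end{equation}
By induction $|f_j|\le C\delta\rho_j\mu_j^{-3}$, and $\|\varphi_j\|_j\le\rho_j/2$ for $j<n$. All the $\varphi_j$ vanish for $t\le0$, so the terms $\sB_j$ do not contribute. On $\{t\le\tau_\eps\}$ the identity \eqref{Rec} therefore gives $f_{j-1}=\theta_{j-1}f_j$. Together with \eqref{Gamma} this propagates the identity $\cL\varphi_j=\theta_jf_j$ from $j=k$ to $j=n-1$, and finally yields $\cL\varphi_n=f_n=\Lambda_n^+[\varphi_n]$. So $\hat u_\eps=\varphi_n$ is a bounded solution of \eqref{Eq} on $[0,\tau_\eps]$.

Since $\Gamma_j$ has vanishing moments, testing $\Gamma_jf_j$ against an $L^1$-normalised bump of scale $\mu$ gives at most $C\rho_j\mu_j^{-1}\min\big(1,(\mu_j/\mu)^2\big)$. So $\hat u_\eps-\varphi_{\mathsf k}$ is deterministically bounded in each $C^{-1-\kappa}$. Also $|\varphi_{\mathsf k}|\le\rho_{\mathsf k}\mu_{\mathsf k}^{-1}$. Tightness follows from the compact embeddings.
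\end{proof}

\section{The mechanics of the induction}\label{SecMech}

\subsection{Structure of the proof.} We use the following four statements. The first two concern the stationary system. The last two concern both systems and all points $z$.
\begin{align*}
\mathsf{par}(k):&\quad|r_k|\le k^{-3/4}\quad\text{and}\quad|bk\lambda_k-1|\le1/2,\\
\mathsf{mar}(k):&\quad|\nu_k|\le k^{-3/4}\quad\text{and}\quad|\sigma_k^2-1|\le k^{-1/4},\\
\mathsf{fl}(k):&\quad\big\|\,|\Lambda_k-\ov{\Lambda_k}|_k(z)\big\|_p\le C_\star\sqrt{p+N}\quad\text{for }2\le p\le\delta^2\rho_k^2,\\
\mathsf{mean}(k):&\quad|\ov{\Lambda_k}|_k+|\ov{F_k}|_k\le N^{-3/4}\rho_k\quad\text{and}\quad[\ov{F_k}{}^{(1)}]_k\le k^{-3/4}\log k.
\end{align*}
We write $\mathsf{all}(k)$ if these four statements hold at all scales $j\in[k,n]$. Steps 1 to 3 show that $\mathsf{all}(k+1)$ and $\mathsf{par}(k)$ imply $\mathsf{all}(k)$. Step 4 chooses the bare constants so that $\mathsf{par}$ never fails. The initial case, that $\mathsf{par}(n)$ implies $\mathsf{all}(n)$, follows from Gaussian moment bounds and the Sobolev embedding.

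Note that $\mathsf{fl}$ only bounds the size of the fluctuations. Their locality is then automatic. For an open set $O\subset\R\times\T^4$ let $d_j(z)=\mu_j^{-1}\operatorname{dist}(z,O^c)$. An exponent $O$ indicates that the noise has been resampled outside $O$.

\begin{lem}\label{LemLoc}
Assume $\mathsf{fl}(i)$ for all $i\ge j$. Then, in both systems and for all $p\ge2$,
\begin{equation}\label{Res}
\big\|\,|F_j-F_j^O|_j(z)\big\|_p\le CC_\star\sqrt{p+N}\,e^{-d_j(z)}.
\end{equation}
For $O=\{t>0\}$ one has $|F_j^+-F_j|_j(z)\le C\delta\rho_je^{-d_j(z)}$, with no assumption. Both bounds hold with $\Lambda$ in place of $F$ where $d_j(z)\ge4$.
\end{lem}

The expectation of $\cQ_j(F_j^+)^{(1)}$ multiplies constant fields by a scalar $q_j^+(t)$. Let $q_j$ be its stationary counterpart. By Lemma \ref{LemLoc} and \eqref{Q1} we can define
\begin{equation}\label{cj}
c_j=\text{the projection on }[-\delta^2,\delta^2]\text{ of }\int_0^\infty\big(q_j^+(t)-q_j\big)\,dt.
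\end{equation}
Taking $O=\emptyset$ in \eqref{Res} bounds $F_j-\ov{F_j}$. So $\mathsf{all}(j)$ implies
\begin{equation}\label{Small}
\big\|\,|F_j-\ov{F_j}|_j\big\|_p+\big\|\,|F_j^{(\le2)}|_j\big\|_p\le CC_\star\sqrt{p+N}\qquad(p\ge2),
\end{equation}
and then \eqref{Q3} gives, for fixed $p$,
\begin{equation}\label{Crude}
\big\|[\cQ_j(F_j)^{(m)}]_j^w\big\|_p\le C_Nj^{-1/2},\quad C_Nj^{-1},\quad C_Nj^{-3/2}\qquad\text{for }m=0,\ 1,\ 3\text{ respectively}.
\end{equation}

\subsection{Step 1: The fluctuations.} This is where uniformity in $N$ matters.

\begin{lem}\label{LemFl}
The statement $\mathsf{all}(k+1)$ implies $\mathsf{fl}(k)$.
\end{lem}

\subsection{Step 2: The expectations and the large fields.}

\begin{lem}\label{LemMean}
The statements $\mathsf{all}(k+1)$, $\mathsf{par}(k)$ and $\mathsf{mar}(k)$ imply $\mathsf{mean}(k)$. They also imply that, in both systems, $T_k$ vanishes on $B(z,\mu_k)$ with probability at least $1-L^{-7k}$. For $k=n$ the last bound follows from $\mathsf{par}(n)$.
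\end{lem}

\subsection{Step 3: The flow of the constants.}

\begin{lem}\label{LemRG}
Assume $\mathsf{all}(k)$. Then
\[
|r_{k-1}-L^2r_k|+|\nu_{k-1}-\nu_k|\le\frac{C_N}k,\qquad|\lambda_{k-1}-\lambda_k|\le\frac{C_N}{k^{3/2}},\qquad|\sigma_{k-1}^2-\sigma_k^2|\le\frac{(\log k)^{C_N}}{k^{1/2}}.
\]
If in addition $k+11J<n$ then
\[
\lambda_{k-1}=\lambda_k+\big(b+o(1)\big)\lambda_k^2,\qquad|\nu_{k-1}-\nu_k|+|\sigma_{k-1}^2-\sigma_k^2|\le\frac{(\log k)^{C_N}}{k^2}.
\]
\end{lem}

Only $O(\log^2n)$ scales violate the condition $k+11J<n$. Summing the increments from $n$ downward shows that $\mathsf{all}(k+1)$ implies $\mathsf{mar}(k)$. This closes the induction.

\subsection{Step 4: Proof of Theorem \ref{ThmMain}.} Set $x_k=k^{3/4}r_k$ and $y_k=2(bk\lambda_k-1)$, so $\mathsf{par}(k)$ says that $(x_k,y_k)\in[-1,1]^2$. Let $(x_n,y_n)$ range over $[-1,1]\times[-\frac12,\frac12]$, and interpolate linearly the points $(x_k,y_k)$ from $k=n$ to $k=k_0$. Denote by $\Psi(x_n,y_n)$ the first point of this path on the boundary of the square $[-1,1]^2$, or its last point if there is none.

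As long as the path has stayed in the closed square, Lemma \ref{LemRG} gives $x_{k-1}=L^2x_k+o(1)$. Over the first $O(\log^2n)$ steps $y$ changes by $o(1)$. Afterwards
\[
y_{k-1}=y_k+k^{-1}\big(y_k(1+y_k/2)+o(1)\big).
\]
So the path leaves the square as soon as it touches its boundary, and $\Psi$ is continuous. Its first coordinate has the sign of $x_n$ when $x_n=\pm1$, and its second coordinate has the sign of $y_n$ when $y_n=\pm\frac12$. By the Poincar\'e--Miranda theorem $\Psi$ has a zero. For this choice $\mathsf{all}(k_0)$ holds and $x_{k_0}=y_{k_0}=0$. Summing the increments of $1/\lambda_k$ from $k_0$ upward gives $bk\lambda_k=1+o(1)$. The bound on $T_k^+$ follows from Lemma \ref{LemMean} and a union bound over $CL^{6k}$ balls. \qed

\section{Proofs of the lemmas}\label{SecProofs}

\subsection{Proof of Lemma \ref{LemLoc}.} Denote by a prime the system we compare with. In the first case set $\omega_j=8C_\star\sqrt{p+N}$. In the second case set $\omega_j=8\delta\rho_j$ and $p=\infty$. In both cases $\omega_{j+1}\le2\omega_j$ and
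\begin{equation}\label{Size}
\big\|\,|\cT\Lambda_j-\cT\Lambda'_j|_j\big\|_p\le\omega_j.
\end{equation}
In the first case this is $\mathsf{fl}(j)$ if $p\le\delta^2\rho_j^2$, and the deterministic bound otherwise.

Assume that $\big\||F_i-F_i'|_i\big\|_p\le C_1\omega_ie^{-d_i}$ for $i>j$, which is clear for $i=n$. By \eqref{Q1} and the support of $\sB_i$ we have $\big\||Q_i-Q_i'|^w_i\big\|_p\le C\delta C_1\omega_ie^{-d_i/64}$. If $d_j(z)\ge4$ the bare forces agree on $B(z,2\mu_j)$. So \eqref{Duh} with $l=n$ gives, for $\delta$ small,
\begin{equation}\label{Far}
\big\|\,|\Lambda_j-\Lambda_j'|_j(z)\big\|_p\le C\delta C_1\omega_j\sum_{i>j}(2L^3)^{i-j}e^{-L^{i-j}(d_j(z)-2)/64}\le\omega_je^{-d_j(z)}.
\end{equation}
With \eqref{Size} this bounds $\cT\Lambda_j-\cT\Lambda_j'$ by $e^4\omega_je^{-d_j}$ everywhere. On $B(z,2\mu_j)$ one has $d_{j+1}/64\ge d_j(z)-2$. So the recursion for $I$ turns a bound $C_2\omega_{j+1}e^{-d_{j+1}}$ on $I_{j+1}-I'_{j+1}$ into the bound
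\[
\big(2e^2C_2/100+C+C\delta C_1\big)\,\omega_je^{-d_j}
\]
on $I_j-I_j'$. The induction closes with $C_1=C_2+e^4$, for $C_2$ large and $\delta$ small. \qed

\subsection{Proof of Lemma \ref{LemFl}.} Let $j>k$. By \eqref{Q1}, \eqref{Res}, \eqref{Small} and $\mathsf{mean}(j)$, for all $p\ge2$,
\begin{equation}\label{dQ}
\begin{aligned}
\big\|\,|Q_j-Q_j^O|_j^w\big\|_p&\le CC_\star\sqrt{p+N}\,\min\Big(\delta,\ N^{-3/4}+\frac{C_\star\sqrt{p+N}}{\rho_j}\Big)e^{-cd_j}\\
&\le CC_\star\delta\sqrt p\,e^{-cd_j}.
\end{aligned}
\end{equation}
We used the first term of the minimum for $p\ge N$. For $p<N$ we used the second, with $N^{-1/4}\le\delta$ and $k_0$ large. Likewise \eqref{Q2} gives
\begin{equation}\label{dQ0}
\big\|\,|Q_j^{(0)}-Q_j^{(0),O}|_j\big\|_p\le CC_\star^2\,\rho_j^{-1}(p+N)\,e^{-cd_j}.
\end{equation}

Fix $z$, unit vectors $e_0,\dots,e_m$ and multi-indices with $\sum_i(1+|a_i|)\le3$. Set $p_i=\mu_k^{-1-|a_i|}(\cdot-z)^{a_i}e_i$ and
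\[
\zeta=\mu_k^3\rho_k^m\ e_0\cdot(\Lambda_k-\ov{\Lambda_k})^{(m)}(z)(p_1,\dots,p_m).
\]
We claim that
\begin{equation}\label{Dir}
\|\zeta\|_p\le C(1+C_\star^2\delta)\sqrt p\qquad\text{for }4\le p\le\delta^2\rho_k^2+N.
\end{equation}
This is enough. Indeed $|\Lambda_k-\ov{\Lambda_k}|_k(z)$ is at most $C\max|\zeta|$, where the maximum is over a net of at most $e^{C_0N}$ choices of the $e_i$ and $a_i$, and $\|\max|\zeta|\|_p\le e^{C_0}\max\|\zeta\|_{p+N}$. We then choose $C_\star$ large and $\delta\le C_\star^{-2}$.

\smallskip

-- {\sl The case $m\ge1$.} Use \eqref{Duh} with $l=n$; the bare term is deterministic. Each $p_i$ has size $L^{-(j-k)}$ at scale $j$. So \eqref{dQ} and Lemma \ref{LemCLT}(b) bound the contribution of $Q_j$ by $CL^{-m(j-k)}C_\star\delta\sqrt p$, which is summable in $j$.

\smallskip

-- {\sl The case $m=0$.} Use \eqref{Duh} with $l=\min(k+J,n)$. By \eqref{dQ0} and Lemma \ref{LemCLT}(c) the terms $Q_j$ contribute at most
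\begin{equation}\label{Near}
\sum_{k<j\le l}CC_\star^2\rho_k^{-1}\big(C_N\sqrt p+CL^{-3(j-k)}p\big)\le\big(o(1)+CC_\star^2\delta\big)\sqrt p.
\end{equation}
It remains to bound $\mu_k^3S_{k,l}\eta_l$, where $\eta_l=e_0\cdot\Lambda_l^{(0)}$. If $l=n$ this is a Gaussian variable of variance at most $C$. So assume that $l=k+J$.

We first bound the variance. By Lemma \ref{LemLoc} and $\mathsf{fl}(l)$ the covariance of $\eta_l$ is at most $C_N\mu_l^{-6}e^{-c|z'-z''|/\mu_l}$. In the stationary system this gives
\[
\mu_k^6\operatorname{Var}(S_{k,l}\eta_l)=\sigma_l^2\,\mu_k^6\int S_{k,l}^2+o(1)\le C.
\]
In the half-line system $\eta_l^+$ vanishes for $t<0$, the strip $\{0\le t\le\mu_k\mu_l\}$ contributes $o(1)$, and beyond it Lemma \ref{LemLoc} allows us to replace $\eta_l^+$ by $\eta_l$. So the same upper bound holds. Adding \eqref{Near} for $p=2$, where the left hand side is $o(1)$, we get $\mu_k^3\|\eta_k\|_2\le C$. The same argument at scale $l$ gives $\mu_l^3\|\eta_l\|_2\le C$.

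Next, \eqref{Far} with \eqref{dQ0} as input gives $\mu_l^3\|\eta_l-\eta_l^O\|_2\le o(1)e^{-d_l}$ where $d_l\ge4$. So $\mu_l^3\eta_l$ satisfies the assumption of Lemma \ref{LemCLT} with $\omega(2)\le C$. It satisfies it with $\omega(p)\le C_N\sqrt p$ by Lemma \ref{LemLoc} and $\mathsf{fl}(l)$, since $\delta^2\rho_k^2+N\le\delta^2\rho_l^2$. Lemma \ref{LemCLT}(a) then gives
\[
\mu_k^3\|S_{k,l}\eta_l\|_p\le C\sqrt p+C_Np^{3/2}L^{-3J/2}\le C\sqrt p.
\]
This proves \eqref{Dir}. \qed

\subsection{Proof of Lemma \ref{LemMean}.} We first show that in both systems
\begin{equation}\label{MeanLoc}
[\ov{\Lambda_k}{}^{(1)}]_k\le Ck^{-3/4},\qquad[\ov{\Lambda_k}{}^{(3)}]_k\le\frac C{Nk}.
\end{equation}
For the stationary system this is $\mathsf{par}(k)$ and $\mathsf{mar}(k)$. For the other one set $\mathsf e_j=\Loc\ov{Q_j^+}-\mathbf 1_{t\ge0}\Loc\ov{Q_j}$. By \eqref{Duh}, \eqref{MeanRec} and a summation by parts,
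\[
\ov{\Lambda_k^+}=\Loc\Big(\theta_k\mathbf 1_{t\ge0}\ov{\Lambda_k}+\sum_{k<j<n}(S_{k,j+1}-S_{k,j})\mathbf 1_{t\ge0}\ov{\Lambda_j}+\sum_{k<j\le n}S_{k,j}\mathsf e_j\Big).
\]
The first two terms satisfy \eqref{MeanLoc}, by \eqref{Sbound} and Lemma \ref{LemScale}.

The coefficients of $\mathsf e_j$ depend only on $t$ and vanish for $t<0$. Apart from $\sB_j$, they obey both \eqref{Crude} and the bound $Ce^{-c\sqrt t/\mu_j}$ that comes from Lemma \ref{LemLoc}. In particular the integral in \eqref{cj} is at most $C_Nj^{-1}\log^2j$, so it is equal to $c_j$. The coefficient of $\nabla_x\varphi$ vanishes by symmetry. The coefficients of $\partial^a\varphi$, for $|a|=2$, and of $\sC$ live on a thin layer, and they contribute to \eqref{MeanLoc} at most $C_NL^{-2(j-k)}\log^4j$ times $j^{-1}$ and $j^{-3/2}$ respectively. The coefficient $\mathsf e_{j,0}$ of $\varphi$ contributes terms $\int\mathsf e_{j,0}(t')g(t')\,dt'$ with $|g'|\le C\mu_k^{-2}$. It has integral $0$ by the choice of $c_j$, so these terms are at most $C_NL^{-2(j-k)}j^{-1}\log^6j$. This proves \eqref{MeanLoc}, and with it $|\ov{\Lambda_k}|_k\le CM^2\rho_k/N\le\delta\rho_k/2$.

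For $k<n$, the supremum of $|\Lambda_k-\ov{\Lambda_k}|_k$ over $B(z,\mu_k)$ is at most $C$ times the average of
\[
|\Lambda_{k+1}-\ov{\Lambda_{k+1}}|_{k+1}+|Q_{k+1}-\ov{Q_{k+1}}|^w_{k+1}
\]
over $B(z,3\mu_k)$. So its $L^p$ norm is at most $CC_\star\sqrt{p+N}$ for $p\le\delta^2\rho_k^2$. This also holds for $k=n$. Take $p=7k\log L$. For $M$ large this exponent is allowed and the norm is at most $\delta\rho_k/(2e)$. Markov's inequality gives the claim about $T_k$. It follows that
\begin{equation}\label{Tsmall}
\big\|\,|T_k|_k\big\|_p\le C_Nk^{-10}\qquad\text{for fixed }p.
\end{equation}

Finally take expectations in the recursion for $I$. In each degree,
\[
\sup|\ov{I_k}|_k\le C\sum_{j>k}100^{k-j}\sup\big(|\ov{\cT\Lambda_j}|_j+|\ov{Q_j}|_j^w\big).
\]
By \eqref{Q1} with $F'=0$ we have $|\ov{Q_j}|^w_j\le CN^{-3/2}\rho_j+o(1)$, and by \eqref{Crude} we have $[\ov{Q_j}{}^{(1)}]_j^w\le C_Nj^{-1}\log^2j$. So $|\ov{F_k}|_k\le CM^2\rho_k/N$ and $[\ov{F_k}{}^{(1)}]_k\le Ck^{-3/4}$. This gives $\mathsf{mean}(k)$ for $N$ and $k_0$ large. \qed

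\subsection{A second order expansion.}\label{SecExp} In this subsection and the next the system is stationary, and $N$ plays no further role. Fix $k$ with $k+11J<n$ and set
\[
l=k+2J,\qquad l'=k+10J.
\]
We consider the scales $j\in[k-J,k+11J]$ for which $\mathsf{all}(j)$ holds, and only the degrees $m\le5$.

We write $D\prec\alpha$ for a force at scale $j$ if $\|[D^{(m)}]_j\|_p\le\alpha(\log k)^{C_N}$, for each fixed $p$ and all large $k$. We use the same notation for random variables, and $O_\prec(\alpha)$ denotes such a term. All the forces below are stationary and satisfy
\begin{equation}\label{QL}
\big\|[D^{(m)}-D^{(m),O}]_j\big\|_p\le\exp\big(C_N\log^3k-cd_j\big),
\end{equation}
since they are obtained from the $F_i$ and $T_i$ by $O(J)$ operations covered by \eqref{Tree}. If $D\prec\alpha$ with $\alpha\ge k^{-10}$, then \eqref{QL} improves to $\alpha(\log k)^{C_N}\exp\big(-d_j/(C_N\log^3k)\big)$. So Lemma \ref{LemCLT} applies with only logarithmic losses. For the same reason $\cov DD\prec\alpha^2$ if $D$ has degree $0$.

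Set $A_j=\ov{F_j}{}^{(1)}$. This is a scalar convolution operator and $A_j\prec k^{-3/4}$. So $U_j=(1-\Gamma_jA_j)^{-1}$ differs from the identity by a smooth kernel with exponential decay and $L^1$ norm $O_\prec(k^{-3/4})$. It preserves the polynomials of degree at most $3$, since $\Gamma_j$ annihilates them.

\begin{lem}\label{LemProp}
Let the $D_j$, for $j\le j_1$, be homogeneous of degree $m$ and satisfy
\[
D_{j-1}[\varphi]=\theta_{j-1}U_jD_j[U_j\varphi]+E_{j-1}[\varphi],
\]
or the same recursion without the $U_j$. Let $\alpha_j\ge k^{-10}$ satisfy $\alpha_{j+1}\le2\alpha_j$, and be constant if $m=0$. If $D_{j_1}\prec\alpha_{j_1}$, $E_j\prec\alpha_j$ and $\Loc\ov{D_j}\prec\alpha_j$, then $D_j\prec\alpha_j$.
\end{lem}

\begin{proof}
Assume first that there is no $U_j$. By the analogue of \eqref{Duh} and Lemma \ref{LemCLT}(a),
\[
\Loc(D_j-\ov{D_j})\prec\sum_{j\le i\le j_1}L^{-m(i-j)}\alpha_i\prec\alpha_j.
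\]
The irrelevant part obeys a recursion like that of $I_j$, which contracts by a factor $1/100$. In the general case put $\theta_{j-1}(U_jD_j[U_j\,\cdot]-D_j)$ in the source. For fixed $p$ the finite number $\Theta=\max_j\|[D_j]_j\|_p/\alpha_j$ then satisfies $\Theta\le(\log k)^{C_N}(1+k^{-3/4}\Theta)$.
\end{proof}

Let $W_j$ be the part of $F_j-A_j$ of degrees $1$ to $5$. By \eqref{Det} we have $F_j^{(m)}\prec k^{(1-m)/2}$, and by \eqref{Small} we have $F_j^{(m)}\prec k^{-m/2}$ for even $m$. These bounds hold in any fixed degree. Lemma \ref{LemProp} started at $k+11J$, with \eqref{Rec}, \eqref{Crude} and \eqref{Tsmall}, gives $W_j^{(1)}\prec k^{-1}$ for $j\le l'$. Hence
\[
W_j\prec k^{-1},\qquad W_j^{(4)},\,W_j^{(5)}\prec k^{-2}\qquad(j\le l').
\]
Define a reference noise by $\Xi_{l'}=F_{l'}^{(0)}$ and $\Xi_{j-1}=\theta_{j-1}U_j\Xi_j$. With $\phi=U_j(\varphi+\Gamma_j\Xi_j)$ and $dW$ the differential of $W$, set
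\[
\cD_jW[\varphi]=\theta_{j-1}U_jW[\phi],\qquad\cB_jW[\varphi]=\theta_{j-1}U_j\,dW[\phi]\big(\Gamma_jU_jW[\phi]\big).
\]

\begin{lem}\label{LemStep}
For $j\le l'$ one has $F_j^{(0)}-\Xi_j\prec k^{-1}$ and
\begin{equation}\label{Step}
\theta_{j-1}(F_j+Q_j)=\theta_{j-1}U_j\big(F_j^{(0)}+A_j\big)+\cD_jW_j+\cB_jW_j+E,
\end{equation}
where $E\prec k^{-2}$ in degrees $0,1,2$ and $E\prec k^{-3}$ in degrees $3,4,5$.
\end{lem}

\begin{proof}
In the tree expansion split each vertex into $F_j^{(0)}$, $A_j$, $W_j$ and the part of degree at least $6$. By \eqref{Tree} and \eqref{Small}, the trees with at least seven vertices of arity at most $1$ sum up to $O_\prec(k^{-3})$. The other trees of degree at most $5$ are finitely many and have at most $16$ vertices. Among them, those with three vertices $W_j$, or one vertex of arity at least $6$, are $O_\prec(k^{-3})$. Summing over all insertions of $A_j$, the trees with zero, one and two vertices $W_j$ give the three terms of \eqref{Step}, with $F_j^{(0)}$ in place of $\Xi_j$.

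In degree $0$ this gives $F_{j-1}^{(0)}=\theta_{j-1}U_jF_j^{(0)}+O_\prec(k^{-1})$, and Lemma \ref{LemProp} gives the first claim. Replacing $F_j^{(0)}$ by $\Xi_j$ then costs $O_\prec(k^{-2})$. In degrees at least $3$ it costs $O_\prec(k^{-3})$, as the terms of $\cD_jW_j$ that change come from $W_j^{(4)}$ and $W_j^{(5)}$.
\end{proof}

In degree $3$ this shows that $\lambda_{j-1}-\lambda_j\prec k^{-2}$, hence $\lambda_j-\lambda_l\prec k^{-2}$. We now compare $W_j$ with explicit polynomials of the reference noise. For $j\le l$ set
\[
\bU_j=U_{j+1}\cdots U_l,\qquad\bS_j=S_{j,l}\bU_j,\qquad\bK_j=\sum_{j<i\le l}\bU_{i-1}\Gamma_i\bS_i,\qquad X_j=\bK_j\Xi_l,
\]
\[
\bP_j[\varphi]=\bS_j\,\sC[\bU_j\varphi+X_j],\qquad H_j[\varphi]=\bS_j\,d\sC[\bU_j\varphi+X_j]\big(\bK_j\sC[\bU_j\varphi+X_j]\big).
\]
Since $X_{j-1}=X_j+\bU_{j-1}\Gamma_j\Xi_j$ we have the exact identities
\begin{equation}\label{Exact}
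\bP_{j-1}=\cD_j\bP_j,\qquad H_{j-1}=\cD_jH_j+\cB_j\bP_j.
\end{equation}
The expectation of $\bP_j^{(1)}$ is $\gamma_j\bS_j\bU_j$, for some number $\gamma_j$. Let $\Pi$ remove from a force its constant term and the expectation of its linear term. Then $P_j=\Pi\bP_j$ satisfies $P_{j-1}=\Pi\cD_jP_j$.

\begin{lem}\label{LemExp}
Set $\alpha_j=k^{-2}+2^{j-l}k^{-1}$, so $\alpha_j\le2k^{-2}$ for $j\le k+J$. For $j\le l$,
\[
P_j\prec1,\qquad W_j-\lambda_lP_j\prec\alpha_j,\qquad W_j^{(m)}-\lambda_l^2H_j^{(m)}\prec k^{-1}\alpha_j\quad(m=4,5).
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{LemProp} from the highest degree down, the higher degrees entering the sources through $\cD_j$. The bounds hold for $j=l$. In degrees $1$ and $2$ all these forces are centred, and in degrees $4$ and $5$ they are irrelevant. In degree $3$ the local parts of the expectations of $P_j$ and $W_j-\lambda_lP_j$ are $\sC$ and $(\lambda_j-\lambda_l)\sC+O(k^{-10})$. This gives the first bound. It gives the second one, since $W_{j-1}=\Pi\cD_jW_j+O_\prec(k^{-2})$ by \eqref{Rec} and \eqref{Step}. For the third one compare \eqref{Step} with \eqref{Exact}. In degrees $4$ and $5$ one has $\cB_j\bP_j=\cB_jP_j$, and $\cB_jW_j-\lambda_l^2\cB_jP_j\prec k^{-1}\alpha_j$.
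\end{proof}

\subsection{Proof of Lemma \ref{LemRG}.} The first three bounds follow from \eqref{MeanRec}, \eqref{Crude} and the Cauchy--Schwarz inequality for $\cov\cdot\cdot$. Assume now that $k+11J<n$. We use \eqref{Step} at scale $k$.

\smallskip

-- {\sl The constants $\nu$.} Up to $O_\prec(k^{-2})$ the expectation of the linear part of \eqref{Step} is
\[
\theta_{k-1}U_kA_k+\lambda_l(\gamma_{k-1}-\gamma_k)\bS_{k-1}\bU_{k-1}.
\]
The operators $\theta$ and $U$ preserve the polynomials of degree $2$. So the local part of this force is $\Loc A_k$ plus a multiple of $\varphi$, and $\nu_{k-1}-\nu_k\prec k^{-2}$.

\smallskip

-- {\sl The strength of the noise.} By \eqref{Step} and Lemma \ref{LemExp},
\[
\Lambda_{k-1}^{(0)}=\theta_{k-1}U_k\Lambda_k^{(0)}+\lambda_l(\cD_kP_k)^{(0)}+O_\prec(k^{-2}),
\]
where
\begin{equation}\label{Const}
(\cD_jP_j)^{(0)}=\bS_{j-1}\big(\sC[X_{j-1}]-\sC[X_j]-\gamma_j(X_{j-1}-X_j)\big)\prec1.
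\end{equation}
Since $\Lambda_k^{(0)}-\Xi_k\prec k^{-1}$ we get
\[
\sigma_{k-1}^2-\sigma_k^2=2\lambda_l\,\cov{\Xi_{l'}}{(\cD_kP_k)^{(0)}}+O_\prec(k^{-2}).
\]
Let $X$ be $X_k$ or $X_{k-1}$. Then $X=g*\Xi_{l'}$ with $\int g=0$, $\|g\|_{L^\infty}\le C\mu_l^{-4}$ and $\|g\|_{L^1}\le C\mu_k^2$. So $\cov{\Xi_{l'}}X=0$, and the pairings do not contribute to $\cov{\Xi_{l'}}{\sC[X]}$. What remains is a fourth cumulant. Lemma \ref{LemCLT}(d) bounds it by $C_N\mu_{l'}^6\mu_k^2\mu_l^{-8}\le L^{-J}$.

\smallskip

-- {\sl The coupling constant.} Evaluate the parts of degree $3$ of \eqref{Step} and \eqref{Exact} on a constant field $e$, and take expectations. As $\Gamma_k$ annihilates constants, $\cB_k\bP_k$ and $\cB_kP_k$ give the same result. Define $\beta_j$ by $\ov{H_j}{}^{(3)}[e]=\beta_j\sC[e]$. Lemma \ref{LemExp} then gives
\[
\lambda_{k-1}-\lambda_k=\lambda_l^2(\beta_{k-1}-\beta_k)+O_\prec(k^{-3}).
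\]
Since $\int\bK_j=0$, only the terms with one factor $X_j$ at each of the two vertices contribute to $\beta_j$. For an orthonormal basis $(e_i)$ one has $\sum_id^2\sC[e]\big(e_i,d\sC[e]e_i\big)=2(N+8)\sC[e]$. Therefore
\[
\beta_j=2(N+8)\int\bK_j(z)\,\E\big[X_j^1(z)X_j^1(0)\big]\,dz.
\]
Take units where $\mu_k=1$ and Fourier variables $p=(\omega,q)$, and set $D=i\omega+|q|^2$. The covariance of $\Xi_{l'}$ is the periodisation of a function with Fourier transform $\sigma_{l'}^2+O(k^{-9})+O(C_N\mu_{l'}|p|)$. The non-zero periods are at distance $L^k$, so they are negligible. Moreover $\int\big(\sum_{k\le i\le l}|\widehat\Gamma_i|\big)^3dp\le CJ$. So we can replace $\sigma_{l'}$ and all the $U_i$ by $1$ at a cost $o(1)$. The sum defining $\bK_j$ then telescopes, and
\[
\beta_j=2(N+8)\int\frac{h_j|h_j|^2\,|\widehat S_{l,l'}|^2}{D|D|^2}\,\frac{dp}{(2\pi)^5}+o(1),\qquad h_j=\widehat\theta_l-\widehat\theta_j\widehat S_{j,l}.
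\]
The functions $h_k|h_k|^2$ and $h_{k-1}|h_{k-1}|^2$ converge to some $f(\omega,q)$ and to $f(L^2\omega,Lq)$, with $f(0)=0$ and $f(\infty)=1$. Their difference is at most $C\min(|p|,|p|^{-1})$. Dominated convergence, and Frullani's formula along the orbits of the parabolic dilations, give
\[
\beta_{k-1}-\beta_k=2(N+8)\int_{1\le|q|\le L}\frac{|q|^2}{(\omega^2+|q|^4)^2}\,\frac{d\omega\,dq}{(2\pi)^5}+o(1)=2(N+8)\,\frac{\log L}{32\pi^2}+o(1).
\]
This is $b+o(1)$. \qed

\section{Proof of Theorem \ref{ThmB}}\label{SecB}

Fix $\widetilde\psi\in C_c^\infty(B(0,1))$ with integral $1$, and let $\psi=S_{0,\infty}^*\widetilde\psi$, where the star denotes the adjoint. Choose the bare constants as in Theorem \ref{ThmMain}, let $k$ be large and assume that $n\ge2k$. Write $Z^\eps_k(z)$ for the quantity $Z_{\mu_k}(z)$ built from $\hat u_\eps$, and set $s_z=\cL\widetilde\psi_z^{\mu_k}$.

\subsection{A stationary observable.} Run the recursion \eqref{Up} with the stationary forces, starting from $\varphi^\circ_{k-J}=0$, and set
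\[
Z_k^\circ(z)=\big\langle F_k[\varphi_k^\circ]^1,s_z\big\rangle.
\]
This field is stationary, centred and bounded by $C\rho_k$. We claim that for $z=(t,x)$ with $t\ge\mu_k$,
\begin{equation}\label{Close}
|Z_k^\eps(z)-Z_k^\circ(z)|\le k^{-10}\qquad\text{on the event }\{\tau_\eps>t+\mu_k\}.
\end{equation}
On this event $\mathsf k\le k/2$, and $f_k=S_{k,n}\cL\hat u_\eps$ near $z$. So $Z_k^\eps(z)=\langle S_{n,\infty}f_k^1,s_z\rangle$, and removing $S_{n,\infty}$ costs at most $C\rho_kL^{-k}$. Set $\|\varphi\|_j^*=\sup_Re^{-R/8}\|\varphi\|_{j,z,R}$. By \eqref{Det} the map $\varphi\mapsto\Gamma_jF_j[\varphi]$ is $C\delta$-Lipschitz for this norm on $\{\|\varphi\|_j\le\rho_j/2\}$. With Lemma \ref{LemLoc} we get
\[
\|\varphi_j-\varphi_j^\circ\|_j^*\le\tfrac12\|\varphi_{j-1}-\varphi_{j-1}^\circ\|_{j-1}^*+C\rho_j\exp\big(-\sqrt t/(8\mu_j)\big).
\]
Hence $\|\varphi_k-\varphi_k^\circ\|_k^*\le C\rho_k2^{-J}$, which gives \eqref{Close}. The same recursion and \eqref{Res} show that
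\begin{equation}\label{Zloc}
\|Z_k^\circ-Z_k^{\circ,O}\|_2\le C_Ne^{-cd_{k-J}}.
\end{equation}

\begin{lem}\label{LemKurt}
The fourth cumulant of $Z_k^\circ(0)$ is $\big(72\int\psi^2|\nabla_x\psi|^2+o(1)\big)\lambda_k$.
\end{lem}

\begin{proof}
We use the notations of Section \ref{SecExp} and units where $\mu_k=1$. The Lipschitz bound above gives $\|\varphi_j^\circ\|_j^*\prec1$. By \eqref{Det} the terms of degree at least $4$ contribute $O_\prec(k^{-3/2})$ to $F_j[\varphi_j^\circ]$. So $F_j[\varphi_j^\circ]-\Xi_j\prec k^{-3/4}$, and
\[
\|\varphi_k^\circ-Y\|_k^*\prec k^{-3/4},\qquad\text{where}\quad Y=\sum_{k-J<j\le k}\Gamma_j\Xi_j.
\]
With Lemma \ref{LemExp} this gives
\[
F_k[\varphi_k^\circ]=F_k^{(0)}+A_kY+\lambda_lP_k[Y]+O_\prec(k^{-3/2}).
\]
Let $\Xi_j'$ solve the same recursion as $\Xi_j$, starting from $\Xi'_{k+J}=F_{k+J}^{(0)}$, and define $Y'$ accordingly. Lemma \ref{LemProp} gives $\|Y-Y'\|_k^*\prec k^{-1}$. With \eqref{Step} and \eqref{Const} it also gives $F_k^{(0)}=\Xi_k'+\lambda_lV+O_\prec(k^{-2})$, where $V\prec1$ is equal to $\bS_k(\sC[X_k]-\sC[X_{k+J}])$ plus a term linear in $\Xi_{l'}$. Therefore
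\[
Z_k^\circ(0)=Z_0+\lambda_lZ_1+O_\prec(k^{-3/2}),\quad Z_0=\big\langle(\Xi_k'+A_kY')^1,s_0\big\rangle,\quad Z_1=\big\langle(V+P_k[Y])^1,s_0\big\rangle.
\]
Both $Z_0$ and $Z_1$ are $O_\prec(1)$. With $X=X_k+\bU_kY$, the field $V+P_k[Y]$ is equal to $\bS_k(\sC[X]-\sC[X_{k+J}])$ plus a term linear in $\Xi_{l'}$.

The variable $Z_0$ is obtained by testing $F^{(0)}_{k+J}$ against a function with $L^\infty$ norm at most $C$ and $L^1$ norm at most $CL^{2J}$. By Lemma \ref{LemCLT}(d) its fourth cumulant is at most $C_NL^{-4J}$. Also $Z_0=Z_{00}+O_\prec(k^{-3/4})$, with $Z_{00}=\langle\Xi_k^1,s_0\rangle$. So the cumulant we look for is
\[
4\lambda_l\,\kappa(Z_{00},Z_{00},Z_{00},Z_1)+O_\prec(k^{-3/2}).
\]
Expand it into cumulants of $\Xi_{l'}$. The kernels of $X$ and $X_{k+J}$ have $L^\infty$ norm at most $CL^{8J}$ and $L^1$ norm at most $CL^{2J}$, while $\mu_{l'}^6=L^{-60J}$. So by Lemma \ref{LemCLT}(d) only the pairings matter, and
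\[
\kappa(Z_{00},Z_{00},Z_{00},Z_1)=6\int(\bS_k^*s_0)\,(g^3-\tilde g^3)+o(1),\qquad g=\E[X^1Z_{00}],\quad\tilde g=\E[X_{k+J}^1Z_{00}].
\]
The function $\bS_k^*s_0$ converges in $L^1$ to $\cL\psi$. Recall that $\sum_{k-J<j\le l}\Gamma_jS_{j,l}=G(\theta_l-\theta_{k-J}S_{k-J,l})$, and note that $\sum_j|\widehat\Gamma_j|\le C|p|^{-2}$. Dominated convergence in Fourier variables shows that $g\to G\cL\psi=\psi$ and $\tilde g\to0$, uniformly. We conclude with $\int\psi^3\cL\psi=3\int\psi^2|\nabla_x\psi|^2$.
\end{proof}

\subsection{Conclusion.} Denote by $\mathfrak c$ the right hand side in Theorem \ref{ThmB}(b). By Theorem \ref{ThmMain} and Lemma \ref{LemKurt} the fourth cumulant of $Z_k^\circ$ is $(\mathfrak c+o(1))/|\log\mu_k|$, uniformly in $\eps$.

\smallskip

(a) Assume that $u$ coincides on $\{0<t<\tau\}$ with a Gaussian distribution. Let $Z$ be the Gaussian variable $Z_{\mu_k}(z)$ built from the latter at $z=(\mu_k,0)$. Pass to a further subsequence along which $(\hat u_\eps,\tau_\eps,Z_k^\circ(z))$ converges in law. By \eqref{Close} and Theorem \ref{ThmA} we can couple $Z$ with a variable $Z^\circ$ such that $|Z-Z^\circ|\le k^{-10}$ outside an event of probability $O(\mu_k^{1/2})$. The variable $Z^\circ$ is bounded by $C\rho_k$ and its fourth cumulant is of exact order $1/k$. The mean and the standard deviation of $Z$ are then $O(\sqrt k)$. So the first four moments of $Z$ and $Z^\circ$ agree up to $O(k^{-8})$, and their fourth cumulants up to $O(k^{-6})$. This is absurd for large $k$.

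\smallskip

(b) Let $\chi$ be supported in $\{t<t_0\}$, with $t_0$ rational. By \eqref{Zloc} the variances of $\int\chi\,(Z_k^\circ)^2$ and $\int\chi\,(Z_k^\circ)^4$ are $O(k^{C_0}\mu_{k-J}^6)$. Use Chebyshev's inequality and \eqref{Close}. There is a sequence $a_k\to0$ such that, for all large $k$ and all $\eps$ with $n\ge2k$,
\[
\Pb\bigg(\tau_\eps>t_0,\ \ \Big|\,|\log\mu_k|\Big\{\int\chi\,(Z_k^\eps)^4-3\Big(\int\chi\,(Z_k^\eps)^2\Big)^2\Big\}-\mathfrak c\Big|>a_k\bigg)\le L^{-k}.
\]
This event is defined by an open condition on $(\hat u_\eps,\tau_\eps)$, so the bound passes to $(u,\tau)$. The Borel--Cantelli lemma ends the proof. \qed

\appendix

\section{Sums of weakly dependent fields}\label{App}

We use three classical inequalities for independent centred real random variables $\eta_1,\dots,\eta_v$ and $p\ge2$. The first is Rosenthal's inequality in the form given by Pinelis \cite{Pin},
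\[
\Big\|\sum\eta_i\Big\|_p\le C_0\sqrt p\,\Big(\sum\|\eta_i\|_2^2\Big)^{1/2}+C_0\,p\,\Big(\sum\|\eta_i\|_p^p\Big)^{1/p}.
\]
If $\|\eta_i\|_q\le\sqrt q$ for all $q\ge2$, the left hand side is at most $C_0\sqrt{vp}$. If $\E|\eta_i|^q\le a\,C_0^q\,q!$ for all integers $q\ge2$, it is at most $C_0(\sqrt{avp}+p)$ by Bernstein's inequality. See \cite[Chapter 2]{BLM} for the last two.

\begin{lem}\label{LemCLT}
Let $\eta$ be a real random field, function of the noise, such that $\|\eta(z)-\eta^O(z)\|_p\le\omega(p)\,e^{-\gamma d_j(z)}$ for all $z$ and $O$, for some $\gamma\in(0,1]$. Let $k<j$ and $\ell=L^{j-k}$, and let $S$ be supported in a ball of radius $2\mu_k$ with $|S|\le\mu_k^{-6}$. Set $\Sigma=\ell^3\int S\,(\eta-\ov\eta)$. The constants below are polynomial in $1/\gamma$.
\begin{itemize}
\item[(a)] One has $\|\Sigma\|_p\le C\big(\sqrt p\,\omega(2)+p\,\ell^{-3+6/p}\,\omega(p)\big)$.
\item[(b)] If $\omega(q)=\sqrt q$ for all $q\ge2$ then $\|\Sigma\|_p\le C\sqrt p$.
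\item[(c)] If $\omega(q)=q+N$ for all $q\ge2$ then $\|\Sigma\|_p\le C_N\sqrt p+C\ell^{-3}p$.
\item[(d)] If $2\le q\le6$ and $\mu_j^3\eta_1,\dots,\mu_j^3\eta_q$ satisfy the assumption, then for $g_1,\dots,g_q$ on $\R\times\T^4$
\[
\big|\kappa\big(\langle\eta_1,g_1\rangle,\dots,\langle\eta_q,g_q\rangle\big)\big|\le C\omega(q)^q\,\mu_j^{3q-6}\,\|g_1\|_{L^1}\prod_{i\ge2}\|g_i\|_{L^\infty}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\eta_R(z)$ be the conditional expectation of $\eta(z)$ given the noise in $B(z,R\mu_j)$. Then $\|\eta-\eta_R\|_p\le\omega(p)e^{-\gamma R}$ and $\eta-\ov\eta=\sum_{R\ge1}(\eta_R-\eta_{R-1})$. Cut the support of $S$ into $O(\ell^6)$ boxes of scale $\mu_j$. For a given $R$, colour them with $O(R^6)$ colours so that boxes of the same colour are at distance larger than $2R\mu_j$. The integrals of $S(\eta_R-\eta_{R-1})$ over the boxes of one colour are independent and centred, with $L^p$ norm at most $C\ell^{-6}\omega(p)e^{-\gamma R}$. Apply the three inequalities above, and sum over the colours and over $R$. For (c) use $(q+N)^q\le e^Ne^qq!$.

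For (d), any $q$ points with diameter $D\mu_j$ split into two groups at distance at least $D\mu_j/q$. Their joint cumulant vanishes when each field is replaced by its conditional expectation with $R=D/(3q)$. So it is at most $C\omega(q)^q\mu_j^{-3q}e^{-\gamma D/(3q)}$. It remains to integrate this bound.
\end{proof}

\end{document}
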